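\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\Exp}{\mathbb E}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}\newcommand{\fh}{\mathfrak h}
\newcommand{\sS}{\mathsf S}\newcommand{\sR}{\mathsf R}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\dG}{\mathrm d\Gamma}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt

\title[Interacting Fermi gas in a dilute random medium]
{Nonlinear Boltzmann limit and quasifreeness for an interacting Fermi gas
in a dilute random medium}
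\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lattice fermions in dimension $d\geq3$ which are scattered by
static random impurities of density $\rho$, and which interact with each
other at these impurities. The coupling is small but fixed. The initial
state is homogeneous and quasifree, and may be arbitrarily far from
equilibrium. We prove that on the time scale $\rho^{-1}$ the state remains
quasifree as $\rho\to0$, and that its momentum distribution solves a
nonlinear quantum Boltzmann equation for all macroscopic times. The collision
operator contains the exact many-body scattering off one impurity.
It conserves energy, increases entropy, and vanishes on Fermi--Dirac
distributions. For weak coupling and large impurities, its solutions converge
to those of the Boltzmann--Uehling--Uhlenbeck equation with an additional
linear scattering term.
\end{abstract}

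\maketitle

\section{Introduction}

We derive a nonlinear quantum Boltzmann equation, for all macroscopic times,
from the Hamiltonian dynamics of an interacting Fermi gas in a random medium.

Chen and Sasaki \cite{CS} considered noninteracting fermions on $\Z^d$,
$d\ge3$, in a weak random potential. Building on the one-particle theory of
\cite{Sp,EY}, they showed that the kinetic limit is quasifree and obeys a
linear Boltzmann equation. They singled out two open problems. One is to
derive the Boltzmann--Uehling--Uhlenbeck (BUU) equation from a pair
interaction. The other is to take a kinetic limit in which disorder and
interaction act together. For the latter, they predicted that energy remains
a collision invariant and that Fermi--Dirac distributions remain stationary.

For weakly interacting fermions, there are formal, conditional, and term by
term results \cite{Hu,HL,ESY,BCEP,LS}, and results on time correlations near
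equilibrium \cite{MNST}. The full limit is still stated as a conjecture in
\cite{LP}. In a random medium, the interaction has been treated in the
Hartree--Fock approximation \cite{CR}, where the limit remains linear. The
common obstacle is the remainder of the Duhamel expansion away from
equilibrium. For classical waves and particles it was overcome in
\cite{DH,DHM}.

We treat the second problem for a medium in which the pair interaction is
carried by the impurities. The Hamiltonian is
\[
 H=H_0+\lambda\sum_{j\in\Omega}V_j .
\]
Here $H_0$ is nearest neighbor hopping, $\Omega\subset\Z^d$ is a random set
of density $\rho$, and $V_j$ is the translate of a fixed local operator which
contains a potential and a pair interaction. Interacting impurities are a
known mechanism of energy relaxation in metals \cite{KG}. The dynamics is
autonomous, of finite range, and contains no noise. For fixed small $\lambda$
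and every $T>0$, we prove that the state at time $T/\rho$ converges to the
quasifree state with momentum distribution $F_T$, where
\[
 \partial_TF=\lambda^2\big[(1-F)\,J_+(F)-F\,J_-(F)\big].
\]
The rates $J_\pm$ include all orders in $\lambda$, and thus the production of
any number of particle-hole pairs. Without pair interactions, this is a low
density limit of the kind studied in \cite{EE}. We know of no published
derivation of a nonlinear kinetic equation of this type, far from equilibrium
and for all $T$.

Both predictions of \cite{CS} hold for this equation. If we next let
$\lambda\to0$, and then enlarge the impurities, we obtain the sum of the linear
Boltzmann operator and the momentum conserving BUU operator, again for all
times. We emphasize that this is an iterated limit. We do not treat a weak
interaction which acts everywhere in space, and we make no claim on the first
problem in that form.

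The main new ingredient is Proposition \ref{prop-mb}. It bounds the Heisenberg
fields in operator norm, for \emph{complex} coupling and any number of
impurities, in terms of a one-particle smoothing norm. It can be viewed as a
version at positive density of the theorems of Kato \cite{Ka} and
Iorio--O'Carroll \cite{IO}. Norm convergence for finitely many impurities goes
back to Botvich and Malyshev \cite{BM}; see also \cite{FMU}. Their argument
uses absolute summability of the propagator, which fails here. We use instead
the second quantization of a solution to a Riccati equation, as in the bounded
real lemma of control theory \cite{Wi}. A pruning argument, modeled on
\cite{BGS}, then gives analyticity in $\lambda$ at all kinetic times. It
remains to take the limit at each fixed order. There we adapt the coherent
potential approximation \cite{So}, the locality of skeleton graphs from
dynamical mean field theory \cite{GKKR}, the method of characteristics for
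resolvents \cite{SW}, and a potential function argument in the spirit of
\cite{SV}.

\section{Definition of the model}

Let $d\geq3$, and let $\mathfrak A$ be the CAR algebra generated by $a_x$,
$a_x^+$, $x\in\Z^d$. We write $dp$ for normalized Haar measure on
$\T^d=(\R/2\pi\Z)^d$. For a bounded function $\varphi$ on $\T^d$, let
\[
 (\varphi a)_x=\sum_y a_y\int\varphi(p)e^{ip(x-y)}dp,\qquad
 n_\varphi=\sum_x a_x^+(\varphi a)_x .
\]
The formal sum $n_\varphi$ is used through its commutators. The kinetic energy
is $H_0=n_E$, with $E(p)=\sum_{i=1}^d\cos p_i$. We denote the corresponding
one-particle operator by $h$ and the free dynamics by $\alpha^0$. For
$0\le F\le1$, let $\omega_F$ be the gauge invariant quasifree state with
\[
 \omega_F(a_y^+a_x)=\int F(p)e^{ip(x-y)}dp .
\]

An impurity is a selfadjoint, particle number conserving polynomial $V$ of
degree at most four in the fields on a finite set $\Lambda\subset\Z^d$. The
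main example is
\begin{equation}\label{eq-V}
 V=\sum_x w(x)a_x^+a_x+\frac12\sum_{x\ne y}v(x,y)\,a_x^+a_y^+a_ya_x ,
\end{equation}
with $w,v$ real and finitely supported, $v$ symmetric, and $v(x,x)=0$.

The medium is a Poisson process with a hard core. Let $r=\rho^{-1/(2d)}$,
which is much smaller than the mean spacing $\rho^{-1/d}$. Take a Poisson
process on $\Z^d\times[0,1]$ with intensity $\rho$ per site, and regard a point
$(x,\theta)$ as a \emph{candidate} arriving at $x$ at time $\theta$. A candidate
is accepted if no earlier candidate lies within distance $r$. Let
$\Omega_\theta$ be the set of sites accepted up to time $\theta$, and let
$\Omega=\Omega_1$. Its law is translation invariant, with density
$\rho(1+O(\rho^{1/2}))$. Let $\alpha_t$ be the dynamics generated by
$H=H_0+\lambda\sum_{j\in\Omega}V_j$, and let
\[
 \omega_t=\omega_{F_0}\circ\alpha_t .
\]

The collision operator is defined by a single impurity. Let $\alpha^\lambda$
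be generated by $H_0+\lambda V$, and let
$\Xi=\lim_{s\to\infty}\alpha^0_{-s}\alpha^\lambda_s$ be the M{\o}ller morphism.
It exists for small $\lambda$; see \cite{BM} or Section \ref{sec-coll}. We set
\[
 N_x=[a_x,V],\qquad X_x=\Xi(N_x),\qquad X(p)=\sum_{x\in\Lambda}e^{-ipx}X_x ,
\]
and
\begin{align}
 J_+(F)(p)&=\int_\R e^{iuE(p)}\,\omega_F\big(X(p)^+\,\alpha^0_u(X(p))\big)\,du,
 \nonumber\\
 J_-(F)(p)&=\int_\R e^{iuE(p)}\,\omega_F\big(\alpha^0_u(X(p))\,X(p)^+\big)\,du,
 \nonumber\\
 Q(F)&=\lambda^2\big[(1-F)J_+(F)-FJ_-(F)\big].\label{eq-Q}
\end{align}
We work in the Banach algebra $\cW$ of functions
$F(p)=\sum_x\int e^{ipx+iuE(p)}d\nu_x(u)$, normed by the infimum of
$\sum_x|\nu_x|(\R)$. It contains all smooth functions, and consists of
continuous ones.

\section{Statement of the main results}

\subsection{The Boltzmann limit}

\begin{theorem}\label{thm-1}
There is $\lambda_0>0$, depending only on $d$ and $V$, such that the following
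holds for $|\lambda|\le\lambda_0$ and every smooth $F_0:\T^d\to[0,1]$. The
equation
\begin{equation}\label{eq-B}
 \partial_TF_T=Q(F_T)
\end{equation}
with initial value $F_0$ has a unique solution in $C^1([0,\infty);\cW)$ with
$0\le F_T\le1$. For all $T>0$ and $x,y\in\Z^d$,
\[
 \lim_{\rho\to0}\omega_{T/\rho}(a_y^+a_x)=\int F_T(p)\,e^{ip(x-y)}\,dp
 \qquad\text{in probability.}
\]
\end{theorem}

We note that $\lambda_0$ depends neither on $T$ nor on $F_0$.

\subsection{Quasifreeness}

Because of the pair interaction, $\omega_t$ is in general not quasifree, even
for a fixed medium. Quasifreeness is restored in the limit.

\begin{theorem}\label{thm-2}
Under the assumptions of Theorem \ref{thm-1}, $\omega_{T/\rho}(B)$ converges to
$\omega_{F_T}(B)$ in probability, and hence in mean, for all $T>0$ and
$B\in\mathfrak A$. In particular,
\[
 \lim_{\rho\to0}\Exp\,\omega_{T/\rho}
 (a^+_{y_1}\cdots a^+_{y_n}a_{x_n}\cdots a_{x_1})
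 =\det\Big[\int F_T(p)e^{ip(x_i-y_l)}dp\Big]_{i,l=1}^n .
\]
\end{theorem}

\subsection{Equilibrium and the BUU equation}

We abbreviate $F=F(p)$, $F'=F(p')$, $F_i=F(p_i)$, likewise for $E$, and
\[
 \mathcal B(F)=\delta(E+E_2-E_3-E_4)
 \big[(1-F)(1-F_2)F_3F_4-FF_2(1-F_3)(1-F_4)\big].
\]
Fourier transforms are defined by $\hat w(p)=\sum_x w(x)e^{-ipx}$.

\begin{theorem}\label{thm-3}
Let $F_T$ be the solution in Theorem \ref{thm-1}.

{\rm(i)} The integrals $\int F_T\,dp$ and $\int EF_T\,dp$ are conserved. If
$0<F_0<1$, the entropy $-\int[F_T\log F_T+(1-F_T)\log(1-F_T)]\,dp$ is
nondecreasing. Every Fermi--Dirac distribution $(1+e^{\beta(E-\mu)})^{-1}$ is
stationary.

{\rm(ii)} Let $V$ be given by \eqref{eq-V}. As $\lambda\to0$,
$F_{T/\lambda^2}$ converges in $\cW$, for every $T$, to the solution of
\begin{align}
 \partial_TF={}&2\pi\int|t_F(p,p')|^2\,\delta(E-E')(F'-F)\,dp'\label{eq-golden}\\
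 &+\pi\int|\hat v(p-p_3,p_2-p_4)-\hat v(p-p_4,p_2-p_3)|^2\,
 \mathcal B(F)\,dp_2dp_3dp_4 ,\nonumber
\end{align}
where $t_F(p,p')=\hat w(p-p')+\int F(q)[\hat v(p-p',0)-\hat v(p-q,q-p')]\,dq$.

{\rm(iii)} Let $w=b\,\delta_0$ and
$v(x,y)=\frac12(\zeta_R(x)+\zeta_R(y))\,U(x-y)$. Here $U$ is real, even and
finitely supported with $U(0)=0$, and $\zeta_R=R^{-d/2}\zeta(\cdot/R)$ for a
real $\zeta\in C_c^\infty(\R^d)$ with $\|\zeta\|_2=1$. As $R\to\infty$, the
solution of \eqref{eq-golden} converges weakly in $L^2$, for every $T$, to the
unique solution $0\le F\le1$ of
\begin{align}
 \partial_TF={}&2\pi b^2\int\delta(E-E')(F'-F)\,dp'\label{eq-BUU}\\
 &+\pi\int|\hat U(p-p_3)-\hat U(p-p_4)|^2\,\mathcal B(F)\,dp_2dp_3 ,
 \qquad p_4=p+p_2-p_3 .\nonumber
\end{align}
\end{theorem}

\section{Proof of Theorem \ref{thm-1}}

\subsection{Free propagator and finite volume}

Let $P^\varphi_u(x)=\int\varphi(p)e^{ipx-iuE(p)}dp$. For smooth $\varphi$,
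\begin{equation}\label{eq-disp}
 \sup_u|P_u^\varphi(x)|+\int_\R|P^\varphi_u(x)|\,du\le C_\varphi\la x\ra^{-1/2}.
\end{equation}
Indeed, $|P^1_u(x)|=\prod_i|J_{x_i}(u)|$ is exponentially small in $|x|$ for
$|u|\le|x|_\infty/2$. Otherwise we apply the Bessel bound
$|J_n(u)|\le C\la u\ra^{-1/4}\la|u|-|n|\ra^{-1/4}$, which follows from
\cite{La,Kr}, to three of the factors. General $\varphi$ follow by convolution.
In particular, the density of states of $h$ is bounded, and
$\int|P^F_u(x)|du\le C\|F\|_\cW$.

Let $\lambda$ be real and $B$ local. By the Lieb--Robinson bound \cite{NSY},
$\alpha_{T/\rho}(B)$ is approximated in norm, up to $o(1)$, by the dynamics
restricted to the ball of radius $\rho^{-3/2}$. We may therefore replace $\Z^d$
by the torus $\T_L$ of side $L=\lceil\rho^{-2}\rceil$. On that ball, the two
media have the same law. The two initial covariances differ there by
$O(\rho^D)$ for every $D$, so that the initial states differ by $o(1)$ in norm
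\cite{PS}. For $|u|\le\rho^{-3/2}$, the propagators on $\T_L$ and $\Z^d$ also
differ by $O(\rho^D)$, an error which we suppress. Sections \ref{sec-mb} to
\ref{sec-limit} take place on $\T_L$, where all expectations are entire
functions of $\lambda$.

\subsection{The collision operator}\label{sec-coll}

Duhamel's formula for one impurity gives
\begin{equation}\label{eq-moller}
 \Xi((\varphi a)_x)=(\varphi a)_x-i\lambda\int_0^\infty\sum_{y\in\Lambda}
 P^\varphi_u(x-y)\,\alpha^0_{-u}(X_y)\,du ,
\end{equation}
and a similar equation for $a^+$. For $\varphi=1$ and $x\in\Lambda$ this system
is closed, since $X_y$ is a polynomial in its left hand sides. Consider formal
integrals of monomials in the free fields $\alpha_u^0(a_x^\#)$ against finite
measures. They form a Banach algebra in the total variation norm, with weight
$c_*^n$ on monomials of degree $n$. For any fixed $c_*$, \eqref{eq-disp} makes
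the system a contraction in this algebra if $\lambda\in\C$ is small. The same
iteration with all times restricted to $[-s,0]$ represents
$\alpha^0_{-s}\alpha^\lambda_s$. Hence $\Xi$ exists, $X_y$ and $X_y^+$ extend
holomorphically in $\lambda$, and $X_y=N_y+O(\lambda)$.

Let $m$ be a monomial of degree $n$. Then $\omega_F(m)$ is a polynomial in $F$
of degree at most $n$, bounded by $1$ for $0\le F\le1$. It is therefore bounded
by $C^n$ for complex $F$ with $\|F\|_\infty\le2$. For odd monomials $m_1,m_2$
of total degree $n$, we claim that
\[
 \int|\omega_F(m_1\alpha^0_um_2)|\,du\le C^n(1+\|F\|_\cW),\qquad
 \int|\omega_F(\{m_1,\alpha^0_um_2\})|\,du\le C^n .
\]
The second bound follows by anticommuting the fields one at a time. For the
first, multiply each Wick contraction between $m_1$ and $m_2$ by
$\vartheta\in[0,1]$. This amounts to replacing $a$ by
$\vartheta a+\sqrt{1-\vartheta^2}\,a'$ in $m_2$, with $a'$ an independent copy.
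The result vanishes at $\vartheta=0$. Its derivative is a sum of at most $n^2$
terms, each a contraction $P^F$ or $P^{1-F}$ times a factor bounded by $C^n$.

We choose $c_*$ large, and then $\lambda_0$ small. It follows that $J_\pm$ are
holomorphic, with values in $\cW$, for $|\lambda|<2\lambda_0$ and $F\in\cW$ with
$\|F\|_\infty<2$. Moreover,
\[
 \|J_+\|_\cW\le C(1+\|F\|_\cW),\qquad \|J_++J_-\|_\cW\le C ,
\]
so that $\|Q(F)\|_\cW\le C\lambda^2(1+\|F\|_\cW)$. For real $\lambda$ and
$0\le F\le1$, Bochner's theorem gives $J_\pm\ge0$. The Euler scheme for
\eqref{eq-B} then preserves $0\le F\le1$, and thus so does the flow. This proves
global existence and uniqueness. By holomorphic dependence on parameters, $F_T$
is holomorphic in $\lambda$ near $[-\lambda_0,\lambda_0]$.

We will need the weak form of $Q$. For real $\varphi\in\cW$,
\begin{equation}\label{eq-weak}
 \int\varphi\,Q(F)\,dp=\lambda\,\omega_F\big(\Xi(i[V,n_\varphi])\big).
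\end{equation}
To see this, note that $i[V,n_\varphi]=i\sum_xN_x^+(\varphi a)_x+\text{h.c.}$
By \eqref{eq-moller}, the right side of \eqref{eq-weak} equals
\[
 2\Re\, i\lambda\sum_x\omega_F\big(X_x^+(\varphi a)_x\big)
 +\lambda^2\int\varphi J_+\,dp .
\]
Wick's theorem gives
$\omega_F(X_x^+(\varphi a)_x)=\omega_F(\{X_x^+,(\psi a)_x\})$ with
$\psi=F\varphi$. Since $V$ commutes with $\{a_x^+,a_y\}$, we have
$i\sum_x\{N_x^+,(\psi a)_x\}+\text{h.c.}=0$. Applying $\omega_F\circ\Xi$ and
\eqref{eq-moller} to this identity, we find that the first term above equals
$-\lambda^2\int\psi(J_++J_-)\,dp$. This proves \eqref{eq-weak}.

\subsection{A many-body smoothing estimate}\label{sec-mb}

In this section $\Omega$ is any set for which the translates $j+\Lambda$ are
disjoint. Let $\Pi$ be the projection onto $\Omega+\Lambda$. For a piecewise
constant function $z:[0,t]\to\C$, let $H(s)=H_0+z(s)\sum_jV_j$, and let
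$\alpha^z_s$ be the resulting Heisenberg evolution. It is an algebra
automorphism, but need not preserve adjoints or norms. On
$L^2([0,t];\ell^2)$ we define
\[
 (K_zf)(s)=|z(s)|^{1/2}\int_0^s\Pi e^{-i(s-s')h}\Pi\,|z(s')|^{1/2}f(s')\,ds' .
\]
Let $\gamma_i$ run over the Majorana fields $a_x+a_x^+$, $i(a_x-a_x^+)$.

\begin{proposition}\label{prop-mb}
There is $c_0>0$, depending only on $V$, such that $\|K_z\|\le c_0$ implies
$\|\alpha_t^z(\gamma_i)\|\le\sqrt3$ for all $i$.
\end{proposition}

\begin{proof}
By continuity in $t$, we may assume that $\|\alpha^z_s(\gamma_i)\|\le2$ for
all $i$ and $s\le t$.

\emph{Step 1: derivatives control odd operators.}
The ordered monomials $\gamma_S$ form a basis of the algebra. Define
$\partial_i\gamma_S=\gamma_i\gamma_S$ if $i\in S$, and $0$ otherwise. Let
$\partial_I$ denote ordered products. If $|S|$ and $|S'|$ are odd, then
\[
 \gamma_S\gamma_{S'}^*=-(-1)^{|S\cap S'|}\gamma_{S'}^*\gamma_S
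 =-\sum_I(-2)^{|I|}(\partial_I\gamma_{S'})^*\,\partial_I\gamma_S ,
\]
since the last product equals $\gamma_{S'}^*\gamma_S$ for $I\subset S\cap S'$,
and vanishes otherwise. Thus, for every odd $B$ and every vector $\xi$,
\begin{equation}\label{eq-odd}
 \|B\xi\|^2+\|B^*\xi\|^2\le\sum_{I\ne\emptyset}2^{|I|}\|(\partial_IB)\xi\|^2 .
\end{equation}

\emph{Step 2: an equation for all derivatives.}
Regard $\gamma_i$ as acting by left multiplication, so that
$\{\partial_i,\partial_l\}=0$ and $\{\partial_i,\gamma_l\}=\delta_{il}$. Right
multiplication by an even monomial is obtained from left multiplication by
substituting $\gamma_i-2\partial_i$ for $\gamma_i$. Hence
$[H(s),\,\cdot\,]=\mathcal D(\gamma,\partial)$ is an even polynomial, each of
whose monomials has distinct indices and contains at least one $\partial$.

Let $c_i^+,c_i$ act on an auxiliary fermionic Fock space with vacuum $|0\ra$,
and anticommute with all $\gamma$, $\partial$. For
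$\mathcal T=\exp(\sum_ic_i^+\partial_i)$, we have
\[
 \mathcal T\gamma_i=(\gamma_i+c_i^+)\mathcal T,\qquad
 \mathcal T\partial_i=\partial_i\mathcal T,\qquad
 \partial_i\mathcal T(|0\ra\otimes B')=c_i\mathcal T(|0\ra\otimes B')
\]
for every $B'$. Fix $B=\alpha^z_t(\gamma_{i_0})$ and a unit vector $\xi$, and
let $B(s)=(\alpha^z_s)^{-1}B$. We consider
\[
 \phi(s)=\big[\alpha_s^z\,\mathcal T(|0\ra\otimes B(s))\big]\xi
 =\sum_I\pm\,c_I^+|0\ra\otimes\alpha^z_s(\partial_IB(s))\,\xi .
\]
Since $\dot B(s)=-i\mathcal DB(s)$, the derivative of $\phi$ is obtained by
inserting $-i[\mathcal D(\gamma+c^+,\partial)-\mathcal D(\gamma,\partial)]$ in
front of $\mathcal T$. Each monomial of this difference contains at least one
$c^+$ and at least one $\partial$. We move the factors $\partial$ to the right
and replace them by factors $c$. The result is
\begin{equation}\label{eq-hier}
 \dot\phi=\dG(\mathsf h)\phi+z(s)\sum_{j\in\Omega}\ \sum_{i,l\in I_j}
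 c_i^+M_{il}(s)\,c_l\,\phi .
\end{equation}
Here $\dG$ and $\Gamma$ denote second quantization. The real antisymmetric
matrix $\mathsf h$, defined by
$H_0=\frac i4\sum\mathsf h_{il}\gamma_i\gamma_l$, is unitarily equivalent to
$ih\oplus(-ih)$. The set $I_j$ consists of the indices on $j+\Lambda$. Finally,
$M_{il}(s)$ is a polynomial of degree at most two in the $c^\#$ and
$\alpha_s^z(\gamma)$ with indices in $I_j$, with bounded coefficients.

The vacuum component decouples from \eqref{eq-hier}, and we discard it. Then
$\phi(t)=c_{i_0}^+|0\ra\otimes\xi$, and the right side of \eqref{eq-odd} equals
$\la\phi(0),\Gamma(2)\phi(0)\ra$.

\emph{Step 3: a Lyapunov function.}
We remove $\dG(\mathsf h)$ by passing to the interaction picture. Let $\Pi_s$
be the projection onto $\bigcup_jI_j$ in this picture. For a one-particle
operator $2\le Z(s)\le3$, put $\tilde\phi=\Gamma(Z^{1/2})\phi$. Conjugation by
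$\Gamma(Z^{1/2})$ turns $c^+(f)$ into $c^+(Z^{1/2}f)$ and $c(f)$ into
$c(Z^{-1/2}f)$. It therefore keeps $M_{il}$ bounded. The Schwarz inequality gives
\[
 \frac d{ds}\|\tilde\phi\|^2\ge\Big\la\tilde\phi,\,
 \dG\Big(Z^{-1/2}\big[\dot Z-C|z|(Z\Pi_sZ+\Pi_s)\big]Z^{-1/2}\Big)
 \tilde\phi\Big\ra ,
\]
where $C$ depends only on $V$. With $b=(C|z|)^{1/2}\Pi_s$, we choose $Z$ as the
solution of
\[
 \dot Z=Zb^2Z+b^2,\qquad Z(0)=2 .
\]
If $Z\le3$ on $[0,t]$, then
$\la\phi(0),\Gamma(2)\phi(0)\ra\le\|\tilde\phi(t)\|^2\le3$, and the claim
follows from \eqref{eq-odd}.

Suppose that $Z$ exists on $[0,s_1]$. Given $f_1$, solve $\dot f=-bg$,
$g=bZf$, with $f(s_1)=f_1$. Then $\frac d{ds}\la f,Zf\ra=|bf|^2-|g|^2$, so that
\[
 \la f_1,Z(s_1)f_1\ra=2|f(0)|^2+\|bf\|_{L^2}^2-\|g\|_{L^2}^2 .
\]
Put $\epsilon^2=Cc_0$. The map $g\mapsto b(s)\int_s^{s_1}bg$ has norm at most
$\epsilon^2$, by the hypothesis on $K_z$. The Gram operator of
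$g\mapsto\int_0^{s_1}bg$ is the sum of this map and its adjoint. Therefore
\[
 |f(0)|\le|f_1|+\sqrt2\epsilon\|g\|,\qquad
 \|bf\|\le\sqrt2\epsilon|f_1|+\epsilon^2\|g\| .
\]
For small $\epsilon$ this gives $Z(s_1)\le3$. Hence $Z$ exists on $[0,t]$, and
$2\le Z\le3$.
\end{proof}

\subsection{One particle in the random medium}

Let $\cL=\log(1/\rho)$. We write $X\prec Y$ for $X\le C\cL^CY$. An event is
\emph{overwhelming} if its complement has probability $O(\rho^D)$ for every
$D$. We use the matrix Freedman inequality \cite{BGM}: an $n\times n$ matrix
martingale with jumps at most $b$, and with both predictable variations at most
$b^2$, exceeds $Cb\cL^2$ in norm with probability at most $2ne^{-\cL^2}$.

Let $R_e=(h-e-i\rho)^{-1}$. Let $\mu(x)$ be $\rho$ plus the number of candidates
at $x$. The vectors $|R_e|^{1/2}\delta_x$ have squared norm $O(\cL)$, and
$\rho\|R_e\|\le1$. Freedman's inequality and a grid in $e$ thus show that
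\begin{equation}\label{eq-crude}
 \sup_e\big\||R_e|^{1/2}\mu\,|R_e|^{1/2}\big\|\le\cL^4,\qquad
 \max_x\mu(x)\le\cL^2
\end{equation}
is overwhelming.

Let $\fh$ be a Hilbert space. We call a convolution operator $A$ on
$\ell^2(\T_L;\fh)$ \emph{tame} if it has the following two properties.
\begin{itemize}
\item Whenever \eqref{eq-crude} holds, the kernel $A(x-y)$ has norm $\prec1$ on
$L^2(\mu';\fh)$, for all measures
$\mu'=\mu+\mu(\cdot-k)+\delta_{x_0}+\delta_{y_0}$.
\item For every $D$, there is a projection $\mathsf p$ on $\fh$ of rank
$\rho^{-O(1)}$ with $\|A-\mathsf pA\mathsf p\|\le\rho^D$.
\end{itemize}
A scalar $A$ with symbol $O(|R_e|)$ is tame, because it factors as
$|R_e|^{1/2}A'|R_e|^{1/2}$ with $A'$ bounded.

A site is \emph{clean} for a set if its distance from that set exceeds $r$. We
put $\delta=r^{-1/3}$.

\begin{lemma}\label{lem-cpa}
Let $A$ be tame and $\theta_0\in[0,1]$. Let $\sigma$ act on $\fh$, with
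$\|\sigma\|\le\cL^{-C_1}$ and $C_1$ large. Let $\tau,\bar A$ be the solution,
obtained by iteration, of
\begin{equation}\label{eq-cpa}
 \tau=\sigma+\sigma\bar A(0)\tau,\qquad \bar A=A+\theta_0\rho A\tau\bar A ,
\end{equation}
and assume that $\|\bar A(x)\|\le\delta$ for $|x|>r$. Fix a set $S$ of at most
two sites, and let $\chi_\theta$ be the indicator of the points of
$\Omega_\theta$ which are clean for $S$. Then
$M=(1-A\chi_{\theta_0}\sigma)^{-1}A$ satisfies, with overwhelming probability,
\[
 \|M(x,y)-\bar A(x-y)\|\le\delta\qquad
 \text{for all $x,y$ clean for $\operatorname{supp}\chi_{\theta_0}$.}
\]
\end{lemma}

\begin{proof}
Consider
\[
 M_\theta=\big(1-A[\chi_\theta\sigma+(\theta_0-\theta)\rho\tau]\big)^{-1}A ,
 \qquad M_0=\bar A,\quad M_{\theta_0}=M .
\]
We stop when \eqref{eq-crude} fails for the candidates seen so far, or when
the asserted bound fails for $M_\theta$ and $\chi_\theta$. Until then, the
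Neumann series shows that $M_\theta$ has norm $\prec1$ on each $L^2(\mu';\fh)$.
Between arrivals, $\partial_\theta M_\theta=-\rho M_\theta\tau M_\theta$. When
a point $q$ is added, $M_\theta$ jumps by
\[
 M_\theta(\cdot,q)\,\tau_q\,M_\theta(q,\cdot),\qquad
 \tau_q=\sigma(1-M_\theta(q,q)\sigma)^{-1}.
\]

Fix $x,y$. Call $q$ \emph{regular} if it is clean for $S\cup\{x,y\}$ and for all
earlier candidates. As long as $x,y$ remain clean, jumps occur exactly at
regular arrivals. Thus $M_\theta(x,y)-\bar A(x-y)$ is a martingale plus the
integral of
\[
 \rho\sum_{q\text{ regular}}M_\theta(x,q)(\tau_q-\tau)M_\theta(q,y)
 -\rho\sum_{q\text{ not regular}}M_\theta(x,q)\,\tau\,M_\theta(q,y).
\]
For regular $q$, we have $\|\tau_q-\tau\|\le4\|\sigma\|^2\delta$. Since
$\mu\ge\rho$, the first sum is $\prec\|\sigma\|^2\delta$. The other sites are
covered by $O(r^d)$ translates of the candidates and $O(r^d)$ single sites.
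Hence the second sum is $\prec\rho r^d=\rho^{1/2}\ll\delta$.

For regular $q$, both $\|M_\theta(x,q)\|$ and $\|M_\theta(q,y)\|$ are at most
$2\delta$. The jumps of the martingale are therefore $\prec\|\sigma\|\delta$,
and its predictable variations are $\prec\|\sigma\|^2\delta^2$. Its increments
begin and end with a factor $A$, so that we may compress it by $\mathsf p$ with
a negligible error. By Freedman's inequality, it is $\prec\|\sigma\|\delta$
with overwhelming probability. For large $C_1$ the total is below $\delta/2$,
up to and including the stopping time. A union bound over $x,y$ completes the
proof.
\end{proof}

All quantities above depend on their parameters with Lipschitz constants
$\rho^{-O(1)}$. We may thus apply the lemma simultaneously to all values of
finitely many continuous parameters, with $2\delta$ in place of $\delta$.

It is essential that the next bound contains no power of $\cL$.

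\begin{proposition}\label{prop-smooth}
There is a constant $\kappa$ such that $\sup_e\|\Pi R_e\Pi\|\le\kappa$ with
probability tending to one.
\end{proposition}

\begin{proof}
We may assume that $|e|\le d+1$, and that $e$ lies on a grid of mesh $\rho^3$.
Let $A$ run over the finite family of real symbols $\pm\Re(e^{ipk}R_e)$,
$\pm\Im(e^{ipk}R_e)$, with $k\in\Lambda-\Lambda$. Let $\chi$ be the indicator
of $\Omega_\theta$. It suffices to bound $Y=\chi A\chi$, acting on
$\ell^2(\Omega_\theta)$.

Apart from the factors $e^{\pm ipk}$, each $A$ is a superposition of
$e^{iuE(p)}$ with weight $O(e^{-\rho|u|})$. By \eqref{eq-disp}, we get
$|\rho^mA^{m+1}(x)|\le C^{m+1}\la x\ra^{-1/2}$. For scalar $\sigma$ in a fixed
disc, the solution of \eqref{eq-cpa} is therefore holomorphic, with
$|\bar A(x)|\le C\la x\ra^{-1/2}$. We apply Lemma \ref{lem-cpa} on the circle
$|\sigma|=\cL^{-C_1}$ and use Cauchy's estimate. This gives
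\begin{equation}\label{eq-mom}
 |((A\chi)^mA)(q,q)|\le C_2^{m+1}\qquad
 \text{for clean $q$ and $m\le2\log\cL+3$.}
\end{equation}
With probability tending to one, this holds for all $e$ and $\theta$. Indeed,
every configuration $\Omega_\theta$ is then attained on a fixed grid of
polynomially small mesh in $\theta$.

Let $\kappa_1$ be large. We stop when \eqref{eq-mom} fails, or when
$\|Y\|\ge\kappa_1$ for some $A$ in the family. Accepting $q$ borders $Y$ by the
vector $y=\chi A\delta_q$ and the entry $A(0)$. Write $y=y_1+y_2$, where $y_1$
is the spectral component in $|Y|\le3C_2$. By \eqref{eq-mom}, $\|y\|\le C_2$ and
\[
 \|y_2\|^2\le(3C_2)^{-2m}\la y,Y^{2m}y\ra\le\cL^{-1}
 \qquad\text{for }m=\lceil\log\cL\rceil .
\]
With $s=\kappa_1^{1/2}$, the bordered matrix is bounded above by
\[
 \big(Y+s^{-1}y_1y_1^*+s^{-1}y_2y_2^*\big)\oplus\big(A(0)+2s\big),
\]
which is block diagonal for the same spectral splitting. We use eigenvalue
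interlacing in the block of $y_1$, and the Golden--Thompson inequality in the
block of $y_2$. It follows that $\Phi=\tr e^{\cL Y}$ increases by at most
\[
 2\cL s^{-1}\la y,e^{\cL Y}y\ra+2e^{\cL(C+2s)} .
\]
Now $\rho\sum_qyy^*=\chi\rho A^2\chi\le\chi(\Im R_e)\chi\le\kappa_1$ before
stopping. Hence the drift of $\Phi$ is at most
$2\cL s\Phi+2\rho L^de^{\cL(C+2s)}$, and
$\Exp\Phi\le e^{\cL(C+4s)}$ for the stopped process. The probability of
reaching $\|Y\|\ge\kappa_1$ is thus at most $Ce^{\cL(C+4s-s^2)}$. For large
$\kappa_1$, this permits a union bound over $e$.
\end{proof}

\subsection{Analyticity at all kinetic times}

\begin{proposition}\label{prop-an}
There is $\lambda_0>0$ with the following property. For every $T$, there are a
constant $C_T$ and an ellipse $\mathcal E_T\subset\C$ containing
$[-\lambda_0,\lambda_0]$ in its interior, such that on the event of Proposition
\ref{prop-smooth},
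\[
 \|\alpha^z_t(\gamma_i)\|\le C_T\qquad
 \text{for all $i$, all $t\le T/\rho$, and all constant $z\in\mathcal E_T$.}
\]
\end{proposition}

\begin{proof}
Divide $[0,t]$ into $K=\lceil T\rceil$ layers of length at most $1/\rho$, and
let $z=z_k$ on layer $k$. Within a layer, conjugation with $e^{\rho s}$ and
Plancherel's theorem bound $K_1$ by $3\kappa$. A block of $K_1$ between two
different layers factors through $\ell^2$. By the Gram argument in Step 3
above, its norm is at most $6\kappa$. Thus
$\|K_z\|\le6\kappa\sum_k|z_k|$. For $\lambda_0\le c_0/(24\kappa)$, Proposition
\ref{prop-mb} gives
\begin{equation}\label{eq-poly}
 \|\alpha^{(1)}_{z_1}\cdots\alpha^{(K)}_{z_K}(\gamma_i)\|\le2
 \qquad\text{if }\ \sum_k|z_k|\le4\lambda_0 ,
\end{equation}
where $\alpha^{(k)}$ is the evolution across layer $k$.

Let all $z_k$ equal $\lambda\in[-\lambda_0,\lambda_0]$. For $k=K,\dots,1$ in
turn, replace $\alpha^{(k)}$ by its Taylor polynomial of degree $n_k$. In step
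$k$, the factors $\alpha^{(1)},\dots,\alpha^{(k-1)}$ are exact and isometric,
so that we may estimate the error with $z_1=\dots=z_{k-1}=0$. We use Cauchy's
estimate in \eqref{eq-poly}, with radius $2\lambda_0$ for $z_k$ and
$2\lambda_0/K$ for $z_l$, $l>k$. The error is at most
\[
 2\cdot2^{-n_k}\prod_{l>k}(2K)^{n_l}.
\]
Choose $n_k=n+\lceil\log_2 2K\rceil\sum_{l>k}n_l$. We obtain polynomials
$p_n(\lambda)$ of degree at most $D_Tn$, within $2K2^{-n}$ of
$\alpha_t(\gamma_i)$ on $[-\lambda_0,\lambda_0]$.

By Bernstein's inequality, $\sum_n(p_{n+1}-p_n)$ converges boundedly on the
ellipse with foci $\pm\lambda_0$ and parameter $2^{1/(2D_T)}$. By the identity
theorem, $\lim p_n$ agrees there with the entire function
$\alpha^z_t(\gamma_i)$.
\end{proof}

Since $\alpha^z_t$ is multiplicative, the expectation of a monomial of fixed
degree is uniformly bounded on $\mathcal E_T$. It remains to identify its
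Taylor coefficients at $\lambda=0$. We denote the coefficient of $\lambda^n$ by
a superscript $(n)$. Constants may now depend on $n$ and $T$.

\subsection{Graph expansion}

Fix $t=T/\rho$. Fix also a finite set $\Lambda'\supset\Lambda$ and a normal
ordered, gauge invariant monomial $B$ on $\Lambda'$, with translates $B_x$. Let
$\cC$ be the Keldysh contour, which traverses $[0,t]$ forth and back, and let
$\fh=L^2(\cC)\otimes\C^{\Lambda'}$. The free contour ordered two-point function
is the convolution operator
\[
 G(x)_{sa,s'a'}=P^\varphi_{s-s'}(x+a-a'),
\]
where $\varphi=1-F_0$ if $s$ is later than $s'$ on $\cC$, and $\varphi=-F_0$
otherwise.

By Wick's theorem, $\omega_t(B_x)^{(n)}$ is a finite sum of connected Feynman
graphs. Each has a root carrying $B_x$, and $n$ vertices of degree two or four
which are summed over $\Omega\times\cC$. Vacuum graphs cancel by unitarity. Let
$\cG$ be the full contour ordered two-point function. Collecting self-energy
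insertions gives the standard skeleton expansion \cite{SvL}, an identity of
formal power series in $\lambda$:
\begin{equation}\label{eq-skel}
 \cG=G+G\Sigma\cG,\qquad \Sigma=\sS[\cG],\qquad \omega_t(B_x)=\sR_{B_x}[\cG].
\end{equation}
Here $\sR$ is the sum of the rooted graphs which cannot be disconnected by
cutting two lines, with $\cG$ on every line. Similarly, $\sS$ is the sum of the
self-energy graphs which have this property once their two external legs are
joined. Signs and symmetry factors play no role below. All degrees are even,
and hence so are all cuts. Thus each of these graphs has a single vertex or is
$4$-edge-connected.

For a kernel $g$ on $\fh$, let $\sS[g]$ and $\sR_B[g]$ be the same sums with all
vertices on one impurity. We define deterministic formal series recursively by
\begin{gather}
 \sigma=\sS[g],\qquad g=\bar g+\bar g\sigma g ,\label{eq-loc}\\
 \tau=\sigma+\sigma\bar g\tau,\qquad \bar G=G+\rho G\tau\bar G,\qquad
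 \bar g=\bar G(0).\label{eq-med}
\end{gather}

\begin{lemma}\label{lem-prof}
Each coefficient of $\sigma$ and $\tau$ is dominated by a finite measure in
$s-s'$. Each coefficient of $\bar G(x)$ is dominated by a function $f_x(s-s')$
with $\|f_x\|_1+\|f_x\|_\infty\le C\la x\ra^{-1/2}$. The same holds for $g$,
with $x=0$. The majorants are independent of $\rho$.
\end{lemma}

\begin{proof}
We use induction on the order. In $\sS[g]$, bound the lines of a spanning tree
by their majorants, and the other lines by constants. This proves the claim for
$\sigma$, and by convolution for $\tau$. Computing in momentum space, we see
that the kernel of $\rho^m(G\tau)^mG$ is a finite sum of terms
\begin{equation}\label{eq-chain}
 \rho^m\int\prod_{i=1}^m\tau(s_i,s_i')\,ds_i\,ds_i'\
 P^\varphi_{s-s'-\sum_i(s_i-s_i')}(x+k).
\end{equation}
Here $k$ is a bounded shift, and $\varphi$ is a product of $m+1$ factors
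$1-F_0$ or $-F_0$, determined by the contour order. For fixed differences
$s_i-s_i'$, the remaining integrals give $(\rho t)^m=T^m$. Now apply
\eqref{eq-disp}. The claim for $g$ follows by convolution.
\end{proof}

\subsection{Locality of the skeleton graphs}

Let $\mathsf W_B[\bar g]$ be the sum of all Wick pairings of $B$, evaluated with
$\bar g$ at time $t$.

\begin{proposition}\label{prop-loc}
For each $n$, with probability tending to one, and uniformly in $j\in\Omega$
and in $x$ clean for $\Omega$,
\[
 \omega_t(B_j)^{(n)}=\sR_B[g]^{(n)}+o(1),\qquad
 \omega_t(B_x)^{(n)}=\mathsf W_B[\bar g]^{(n)}+o(1).
\]
\end{proposition}

\begin{proof}
We first check that $G$ is tame. Its blocks are sums of retarded and advanced
kernels. After conjugation with $e^{\pm\rho s}$, Plancherel's theorem in time
reduces these to symbols $O(|R_e|)$. Approximation by step functions in time
provides $\mathsf p$.

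The operator $G$ remains tame if we add two unit atoms to the measure on $\cC$.
Indeed, the row of $G$ at an atom factors through $\ell^2(\T_L)$. The Gram
operator of one factor is a kernel of the type just estimated. The other factor
is bounded by means of the second inequality in \eqref{eq-crude}. Operator norm
bounds on this enlarged space control pointwise values of kernels. They also
control the \emph{row norm}, the supremum of the $L^2$-norms of rows and
columns.

Call a quantity \emph{negligible} if it is $O(\rho^c)$ for some $c>0$. We prove
the following by induction on $n$, for $x$ clean.
\begin{itemize}
\item[(a)] $\Sigma^{(n)}-\bigoplus_{j\in\Omega}\sigma^{(n)}$ has negligible
Schur norm, the supremum of the $L^1$-norms of rows and columns.
\item[(b)] On $(\Omega\cup\{x\})\times\cC$, the row norm and the supremum of
$\cG^{(n)}$ are $\prec1$.
\item[(c)] On the same set, $\cG^{(n)}$ is uniformly within a negligible error
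of the block diagonal kernel which equals $g^{(n)}$ at each impurity and
$\bar g^{(n)}$ at $x$.
\end{itemize}
For $n=0$, this follows from tameness and \eqref{eq-disp}.

By the theorem of Nash-Williams \cite{NW}, a multigraph has two edge-disjoint
spanning trees if every partition of its vertices into $m$ parts is crossed by
at least $2(m-1)$ edges. A $4$-edge-connected graph therefore has two such trees
after the removal of any two edges. Consider a skeleton graph with one vertex
fixed, and single out any line $e_0$. We apply the Schwarz inequality to two
disjoint spanning trees which avoid $e_0$ and the joined external legs. We
integrate each tree from its leaves, and bound all other lines by their suprema.
By (b) at lower orders, the integral of the absolute value of the amplitude is
\begin{equation}\label{eq-two}
 \prec\ \sup|\text{kernel on }e_0| .
\end{equation}

If the vertices do not all lie on one impurity, then some line joins two
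different impurities. Choosing it as $e_0$, we see from (c) at lower orders that
such configurations are negligible. In the remaining ones, we replace $\cG$ by
$g$ one line at a time, choosing that line as $e_0$. Graphs with one vertex
contain only loops, to which (c) applies directly. This proves (a).

The coefficient $\cG^{(n)}$ is a finite sum of chains
$G\Sigma^{(m_1)}G\cdots\Sigma^{(m_k)}G$. We bound the outer factors in row norm
and the inner ones in operator norm. This proves (b). It also shows that
replacing each $\Sigma^{(m)}$ by $\bigoplus\sigma^{(m)}$ causes a uniformly
negligible error. The resulting sum is the $n$-th Taylor coefficient of
\[
 M=(1-G1_\Omega\sigma(z))^{-1}G,\qquad
 \sigma(z)=\sum_{m\le n}z^m\sigma^{(m)} .
\]

We apply Lemma \ref{lem-cpa} on the circle $|z|=\delta^{1/(2n)}$, with
$\sigma(z)$ acting as zero on the two atoms. To verify its hypothesis, note that
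$\bar A$ is holomorphic and $\prec1$ for $|z|\le\cL^{-C}$. Thus only finitely
many of its Taylor coefficients matter, and each is $O(\la x\ra^{-1/2})$ by the
proof of Lemma \ref{lem-prof}. Up to order $n$, they are the coefficients of
$\bar G$.

Let $S$ consist of one or two points of $\Omega\cup\{x\}$. By the hard core,
the lemma describes $M$ with just the impurities in $S$ removed. That kernel,
restricted to $S$, equals $\bigoplus_S\bar A(0)$ up to $O(\delta)$. Restoring an
impurity in $S$ by the resolvent identity changes its block to
$(1-\bar A(0)\sigma)^{-1}\bar A(0)$, up to an error $\prec\delta$. Cauchy's
estimate now gives (c), with an error $\prec\delta^{1/2}$. A union bound makes
this uniform in $S$ and in the positions of the atoms.

Finally, we apply \eqref{eq-two} to the rooted graphs, with the root fixed. If
the root is at $j$, this gives the first assertion as above. If the root is at
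a clean site, every graph with a further vertex contains a negligible line.
Only the Wick pairings remain.
\end{proof}

\subsection{Identification of the limit}\label{sec-limit}

Define a deterministic formal series $F^\rho_T(p)$ by equating $\bar G$ at time
$t$ with the free propagator of occupation $F_T^\rho$. By \eqref{eq-chain}, its
coefficients are bounded uniformly in $\rho$ and $p$.

Let $s,s'\in[t-R,t]$. The part of \eqref{eq-chain} in which some integration
time exceeds $t-R$ is $O(\rho R)$. In the remaining part, $\varphi$ does not
depend on $s,s'$. Therefore, coefficientwise,
\begin{equation}\label{eq-near}
 \bar G=G\big|_{F_0\to F_T^\rho}+O(\rho R)\qquad\text{for }s,s'\in[t-R,t].
\end{equation}

We claim that $(F^\rho_T)^{(n)}\to F_T^{(n)}$ weakly for all $T$, where $F_T$
solves \eqref{eq-B}. This is clear for $n=0$. Assume it for all orders below
$n$, and shift the time $t$ to $0$. By \eqref{eq-near}, these orders of $\bar g$
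converge pointwise to those of the free propagator with occupation $F_T$. By
Lemma \ref{lem-prof} and dominated convergence, the same orders of $g$ and
$\sR_B[g]$ converge. Their limits are determined by \eqref{eq-loc} on the contour
over $(-\infty,0]$, with that free propagator in place of $\bar g$.

On the contour over $[-s,0]$, the latter equations are exactly \eqref{eq-skel}
for one impurity and the initial state $\omega_{F_T}$. They compute
$\omega_{F_T}(\alpha^0_{-s}\alpha^\lambda_sB)$. We may let $s\to\infty$ by
dominated convergence, because $F_T^{(m)}\in\cW$. We conclude that
\begin{equation}\label{eq-imp}
 \sR_B[g]^{(m)}\longrightarrow\omega_{F_T}(\Xi(B))^{(m)},\qquad m<n .
\end{equation}

Let $\varphi$ be a real trigonometric polynomial, and let $B=i[V,n_\varphi]$,
a sum of local monomials. Since $H_0$ commutes with $n_\varphi$,
\begin{equation}\label{eq-exact}
 \frac{\omega_{T/\rho}(n_\varphi)-\omega_0(n_\varphi)}{L^d}
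 =\lambda\int_0^T\frac1{\rho L^d}\sum_{j\in\Omega}\omega_{T'/\rho}(B_j)\,dT' .
\end{equation}
We take the coefficient of $\lambda^n$. By Proposition \ref{prop-an}, the
coefficients of all local expectations are uniformly bounded, on an event of
probability tending to one. Moreover, $|\Omega|/(\rho L^d)$ and the fraction of
clean sites tend to one in probability.

By Proposition \ref{prop-loc}, the left side is
$\int\varphi(F^\rho_T)^{(n)}dp+o(1)$. The right side involves only orders below
$n$, because of the factor $\lambda$. By Proposition \ref{prop-loc},
\eqref{eq-imp}, and \eqref{eq-weak}, it converges in probability to
\[
 \int_0^T\!\!\int\varphi\,Q(F_{T'})^{(n)}\,dp\,dT'=\int\varphi F_T^{(n)}dp .
\]
This proves the claim.

The origin is clean with probability $1-O(\rho^{1/2})$. Hence every Taylor
coefficient of $\omega_{T/\rho}(a_y^+a_x)$ converges in probability to the
corresponding coefficient of $\int F_Te^{ip(x-y)}dp$. Every sequence
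$\rho\to0$ has a subsequence along which, under any coupling, almost surely all
coefficients converge and the bound of Proposition \ref{prop-an} eventually
holds. By Vitali's theorem, we then have convergence throughout $\mathcal E_T$.
By Section \ref{sec-coll} and the identity theorem, the limit equals
$\int F_Te^{ip(x-y)}dp$ on $[-\lambda_0,\lambda_0]$. This proves Theorem
\ref{thm-1}.\qed

\section{Proof of Theorem \ref{thm-2}}

By norm density and gauge invariance, it suffices to consider a normal ordered,
gauge invariant monomial $B$. Proposition \ref{prop-loc} at the origin shows
that
\[
 \omega_{T/\rho}(B)^{(n)}=\mathsf W_B[\bar g]^{(n)}+o(1)
\]
in probability. By \eqref{eq-near} and the convergence of $F^\rho_T$, the right
side tends to $\omega_{F_T}(B)^{(n)}$. Proposition \ref{prop-an} bounds
$\omega_{T/\rho}(B)$ on $\mathcal E_T$, and $\omega_{F_T}(B)$ is holomorphic
near $[-\lambda_0,\lambda_0]$. We conclude by Vitali's theorem as before.\qed

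\section{Proof of Theorem \ref{thm-3}}

\subsection{Conservation laws and equilibrium}

By continuity, \eqref{eq-weak} holds for all continuous real $\varphi$. For
$\varphi=1$ the commutator vanishes. For $\varphi=E$ it equals
$-i[H_0+\lambda V,V]$. This has zero expectation, since $\omega_F\circ\Xi$ is
invariant under $\alpha^\lambda$.

The rates in \eqref{eq-Q} are bounded, so that $0<F_T<1$ is preserved. Let
$\varphi=\log((1-F)/F)$. The entropy balance formula of \cite{JP} states that
the relative entropy of $\omega_F\circ\alpha^\lambda_s$ with respect to
$\omega_F$ equals
\[
 \int_0^s\omega_F\big(\alpha^\lambda_{s'}(i[\lambda V,n_\varphi])\big)\,ds' .
\]
This quantity is nonnegative. Dividing by $s$ and letting $s\to\infty$, we obtain
$\int\varphi\,Q(F)\,dp\ge0$, which is the derivative of the entropy.

If $F$ is a Fermi--Dirac distribution, then $\omega_F$ is a KMS state for the
free dynamics. The operator $X(p)$ lowers the particle number by one. Hence
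$J_+=e^{-\beta(E-\mu)}J_-$, and $Q(F)=0$. This proves (i).

\subsection{Weak coupling}

By Section \ref{sec-coll}, $\lambda^{-2}Q$ is holomorphic at $\lambda=0$. It is
Lipschitz on bounded subsets of $\{F\in\cW:0\le F\le1\}$ and grows at most
linearly, both uniformly in $\lambda$. By Gronwall's inequality,
$F_{T/\lambda^2}$ converges to the solution of the equation in which $X_x$ is
replaced by
\[
 N_x=w(x)a_x+\sum_yv(x,y)\,a_y^+a_ya_x .
\]
We Wick order $N_x$ with respect to $\omega_F$. Its linear part has the kernel
$t_F$, and gives the first term of \eqref{eq-golden}. Its cubic part is
orthogonal to the linear one, and gives the second term. This proves (ii).

\subsection{Large impurities}

Let $F^R$ solve \eqref{eq-golden}. We have
$\hat v(p,q)=\frac12\hat\zeta_R(p+q)(\hat U(p)+\hat U(q))$. Tested against a
smooth $\varphi$, the inelastic term is therefore a finite sum of expressions
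\begin{equation}\label{eq-four}
 \int_\R du\sum_xc_R(x)\,P_u^{f_1}(x)P_u^{f_2}(x)
 \overline{P_u^{f_3}(x)P_u^{f_4}(x)} .
\end{equation}
Here $c_R(x)=\sum_y\zeta_R(x+y)\zeta_R(y)$ is bounded and tends to $1$ pointwise.
Each $f_i$ is a fixed smooth function, or such a function times $F^R$. The
quartic terms in $\mathcal B(F)$ cancel, so that at least one $f_i$ is fixed.

For $d\ge3$, the Strichartz estimate
$\|P^f\|_{L^4(\R\times\Z^d)}\le C\|f\|_2$ holds \cite{SK}. It bounds
\eqref{eq-four} uniformly in $R$. With $c_R=1$, it defines the BUU operator in
\eqref{eq-BUU}, and shows that this operator is Lipschitz in $L^2$ on
$\{0\le F\le1\}$. The linear term is bounded on $L^2$, so that solutions are
unique.

Now suppose that $F^R\to F$ weakly. Then the propagators converge pointwise.
The product of $c_R$ and three of them converges weakly in $L^{4/3}$, while the
fourth is fixed in $L^4$. Thus \eqref{eq-four} converges.

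For the elastic term, write $t_F=b+k_R$, where $k_R$ is a Hermitian kernel with
$|k_R(p,p')|\le C|\hat\zeta_R(p-p')|$. Let
$d\mathfrak m=\delta(E-E')\,dp\,dp'$. The marginal of $\mathfrak m$ in $q=p-p'$
has the density
\[
 \frac1{2\pi}\int\prod_iJ_0\big(2u\sin(q_i/2)\big)\,du\le C|q_1q_2q_3|^{-1/3}.
\]
Consequently,
\[
 \int|k_R|\,d\mathfrak m\le CR^{1-d/2},\qquad
 \int|k_R|^2|\varphi(p)-\varphi(p')|^2\,d\mathfrak m\le C_\varphi R^{-1}.
\]
Differentiating $\|F^R\|_2^2$ and using the bound on \eqref{eq-four}, we also get
\[
 \int_0^T\!\!\int|k_R|^2|F^R(p)-F^R(p')|^2\,d\mathfrak m\,dT'\le C_T .
\]
By symmetrization and the Schwarz inequality, all terms containing $k_R$ vanish
in the time integrated weak formulation as $R\to\infty$. The same bounds show
that $\int\varphi F^R_T\,dp$ is equicontinuous in $T$. Hence every subsequence
has a weak limit point, which solves \eqref{eq-BUU}. Uniqueness completes the
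proof of (iii).\qed

\parskip=0pt
\end{document}
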